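\documentclass[fontsize=11pt,DIV=12]{scrartcl}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\h}{\mathfrak{h}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\KL}{KL}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\rho}{\varrho}

\begin{document}

\title{Exact entropy asymptotics for centred random walks: the case of polycyclic and rational solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
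\maketitle

\begin{abstract}
Let $(g_n)_{n\ge1}$ be i.i.d.\ with law $\mu$ on a finitely generated, virtually solvable group $\Gamma$ of rational matrices, for instance on any polycyclic group. For $\mu$ irreducible, centred and square integrable, we study the information and the entropy
$$I_n=-\log\mu^{*n}(g_1\cdots g_n),\qquad H_n=\E I_n .$$
We show that $I_n/\sqrt n$ converges in law to an explicit sum of Brownian last passage times, one for each place of $\Q$, and that $H_n/\sqrt n$ converges to the mean of this sum. Unless $\Gamma$ is virtually nilpotent, the limit law is absolutely continuous with support $[0,\infty)$, so that equipartition fails. As an application, we find the logarithmic asymptotics of the size of the smallest set carrying a given part of the mass of $\mu^{*n}$.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finitely generated, virtually solvable subgroup of $GL(d_0,\Q)$ with word length $|\cdot|$, let $(g_n)_{n\ge1}$ be i.i.d.\ elements of $\Gamma$ with law $\mu$, and put $X_n:=g_1\cdots g_n$. Every virtually polycyclic group is of this kind \cite{Segal}. So are the Baumslag--Solitar groups $BS(1,q)$ and, by the Tits alternative and restriction of scalars, all finitely generated amenable linear groups over number fields. We assume that
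\begin{align}
&\supp\mu\text{ generates $\Gamma$ as a semigroup},\label{A1}\tag{A1}\\
&\E|g_1|^2<\infty.\label{A2}\tag{A2}
\end{align}
The \emph{information} and the \emph{entropy} of the walk are
$$I_n:=-\log\mu^{*n}(X_n),\qquad H_n:=\E I_n .$$
By the Shannon theorem of Derriennic \cite{Der} and Kaimanovich and Vershik \cite{KV}, $I_n/n$ converges a.s.\ and in $L^1$ to a constant. If $\mu$ is centred, that is,
\begin{equation}\label{A3}\tag{A3}
\E\varphi(g_1)=0\quad\text{for every homomorphism }\varphi:\Gamma\to\R,
\end{equation}
then this constant is zero, see \cite{Kai,BS}. In particular this happens for every symmetric $\mu$. The Shannon theorem then leaves two problems: to find the asymptotics of $H_n$, and to find the distribution of $I_n$ on the scale $H_n$.

The study of sublinear entropy growth goes back to Vershik \cite{Ver} and Erschler \cite{Ers}. A wide range of orders of growth occurs among solvable groups \cite{BZ}; see also \cite{Gou} for recent general inequalities. For lamplighter groups over $\Z$ both problems reduce to the range of the projected walk. For our groups less is known. If $\Gamma$ has exponential growth and $\mu$ is symmetric with finite support, then $-\log\mu^{*2n}(e)$ is of order $n^{1/3}$ \cite{Alex,PSC}, and a theorem of Peres and Zheng \cite{PZ} gives $H_n=O(\sqrt n)$. The rate of escape is known to have exponent $1/2$ in many cases \cite{Rev,Tho}. These results concern orders of magnitude. To our knowledge, neither the existence of $\lim H_n/\sqrt n$ nor a limit law for $I_n$ has been established, even for lattices in Sol.

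Here we solve both problems under \eqref{A1}--\eqref{A3}. In the simplest case, $\Gamma=\Z^2\rtimes_A\Z$ with $A\in SL(2,\Z)$ having an eigenvalue $\lambda>1$, the answer is
\begin{equation}\label{sol}
\frac{I_n}{\sqrt n}\ \xrightarrow{\ d\ }\ \log\lambda\,\Bigl(\max_{[0,1]}W-\min_{[0,1]}W\Bigr),\qquad H_n\sim\sigma\log\lambda\,\sqrt{\frac{8n}{\pi}},
\end{equation}
where $\sigma^2$ is the variance of the $\Z$-coordinate of $g_1$ and $W$ is a Brownian motion with variance $\sigma^2$. If the unipotent part of $\Gamma$ is not abelian, the limit can also depend on the order in which $W$ visits the points of its range.

The proof compares $X_n$, in relative entropy, with a product of boundedly many continuous random variables. The entropy of such a product can be read off from a Jacobian. The main input to the comparison is the submodularity of entropy from \cite{KV}. All places of $\Q$ are used simultaneously, as in \cite{BS} for Poisson boundaries; compare also the entropy bounds of \cite{BV} in terms of Mahler measure.

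Section \ref{sect:prior} collects the facts we need, and Section \ref{sect:statement} contains the results. Sections \ref{sect:layer} and \ref{sect:poly} prepare the proofs, which are completed in Sections \ref{sect:conv} and \ref{sect:nondeg}.

\section{Prior results}\label{sect:prior}

Constants $c,C>0$ depend only on $\Gamma$, $\mu$ and choices made once and for all. Any further dependence is shown by a subscript.

We begin with the structure of $\Gamma$. Let $G$ be its Zariski closure, $U$ the unipotent radical of $G$ and $d:=\dim U$. By Mostow's theorem \cite{Mos}, $G=U\rtimes L$ over $\Q$ with $L$ reductive, and here $L^\circ$ is a torus. The projection $T$ of $\Gamma$ to $L(\Q)$ is Zariski dense in $L$. It has a normal subgroup $T_0\subset L^\circ$ of finite index, which we identify with $\Z^k$. If $d=0$, then $\Gamma$ is virtually abelian and $H_n=O(\log n)$, so we suppose $d\ge1$.

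We identify $U$ with its Lie algebra. We write $x\circ y$ for the group law, so that the inverse of $x$ is $-x$, and $tx$ for the linear action of $t\in T$ by conjugation. Writing $g_n=(Q_n,M_n)\in U\rtimes T$, we have $X_n=(R_n,\Pi_n)$ with
\begin{equation}\label{Rn}
\Pi_n=M_1\cdots M_n,\qquad R_n=Q_1\circ\Pi_1Q_2\circ\dots\circ\Pi_{n-1}Q_n .
\end{equation}

\begin{proposition}\label{prop:structure}
There is a decomposition $U=V_1\oplus\dots\oplus V_s$ into $T$-invariant rational subspaces such that each $U_j:=V_j\oplus\dots\oplus V_s$ is a normal subgroup of $G$ and, with $U_{s+1}:=\{0\}$:
\begin{itemize}
\item[(i)] the product of any number of elements of $U$ is a polynomial map of degree at most $s$, and $(x\circ y)_j-x_j-y_j$ depends only on the components of $x$ and $y$ of index less than $j$;
\item[(ii)] $\Gamma$ acts on $U_j/U_{j+1}\cong V_j$ through $T$;
\item[(iii)] if $T_0$ acts nontrivially on $V_j$, then the $j$-th components of the elements of $\Gamma\cap U_j$ span $V_j$.
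\end{itemize}
\end{proposition}

\begin{proof}
Refine the lower central series of $U$ to a flag $(U_j)$ of rational $L$-invariant subspaces with irreducible quotients, and choose invariant complements $V_j$. Then $[U,U_j]\subset U_{j+1}$, which gives (ii) and, by the Campbell--Hausdorff formula, (i).

For (iii), the commutator subgroup of $\Gamma\cap G^\circ$ is Zariski dense in the unipotent group $[G^\circ,G^\circ]$. By Mal'cev's theory \cite[Chapter 6]{Segal}, every rational point of $[G^\circ,G^\circ]$ therefore has a positive power in $\Gamma$. Apply this to $tx\circ(-x)\in U_j$, where $t\in T_0$, $x\in V_j(\Q)$ and $tx\ne x$. Thus the span in (iii) is nonzero. It is $T$-invariant, so it equals $V_j$.
\end{proof}

Fix a rational basis of $U$ adapted to the $V_j$. Choose a finite set $\mathcal P$ of places of $\Q$, containing $\infty$, such that the ring $\mathcal O:=\Z[1/p:p\in\mathcal P,\ p\neq\infty]$ contains the coefficients of the group law, the entries of the matrices by which $T$ acts, and the $U$-coordinates of a finite generating set of $\Gamma$. Then $\Lambda:=\mathcal O^d$ is a $T$-invariant subgroup of $U(\Q)$ and $\Gamma\subset\Lambda\rtimes T$.

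Put $\Q_\infty:=\R$ and $\A:=\prod_{v\in\mathcal P}\Q_v$, and embed $\Lambda$ diagonally in $U(\A)=\A^d$. Let $\|x\|$ be the largest absolute value of a coordinate of $x$ at a place of $\mathcal P$, and let $\vol$ denote the product Haar measure. It is invariant under left and right translations for $\circ$. By the product formula, $T$ preserves $\vol$ on each $V_j(\A)$. The set
$$D:=\Bigl([0,1)\times\prod_{p\in\mathcal P\setminus\{\infty\}}\Z_p\Bigr)^d$$
has volume one. By Proposition \ref{prop:structure}(i), for each $t\in T$ every element of $U(\A)$ can be written uniquely as $x\circ to$ with $x\in\Lambda$ and $o\in D$. Also,
\begin{equation}\label{triple}
\|(x\circ y\circ z)_j-x_j-y_j-z_j\|\le C\rho^s
\end{equation}
whenever $\rho\ge1$ bounds the components of $x,y,z$ of index less than $j$.

Over $\overline\Q$, the action of $T_0$ on $U$ is diagonal, with characters $\alpha_1,\dots,\alpha_d$. Extend each absolute value $|\cdot|_v$ to $\overline\Q$. For a character $w:T_0\to\overline\Q^{\,*}$, let $w^v$ be the linear form on $\R^k$ that extends $\log|w|_v$. Put
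$$\mathcal X:=\{\alpha_\iota^v:\ 1\le\iota\le d,\ v\in\mathcal P\}.$$
Conjugation by $t\in T$ defines a linear map $\bar t$ of $\R^k$, and these maps form a finite group. We give $\R^k$ an invariant Euclidean norm, scaled so that $|\chi(x)|\le|x|$ for all $\chi\in\mathcal X$.

Next we recall the invariance principle on $T$. The extension of the finite group $T/T_0$ by $\R^k$ splits. Hence there is a map $a:T\to\R^k$, equal to the identity on $T_0$, with $a(tt')=a(t)+\bar t\,a(t')$. In particular $|a(t^{-1}t')|=|a(t')-a(t)|$. The projection of $a$ to the invariant vectors is a homomorphism, so it has mean zero by \eqref{A3}. The orthogonal complement of the invariant vectors is the range of $\E\overline{M_1}-\mathrm{Id}$. After adding a coboundary to $a$, we may therefore assume that $\E a(M_1)=0$. Put
$$S_n:=a(\Pi_n),\qquad S^{(n)}(u):=S_{\lfloor un\rfloor}\quad(0\le u\le1),$$
$$\osc_n(m):=\max\{|S_i-S_{i'}|:\ i,i'\le n,\ |i-i'|\le n/m+1\}.$$

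\begin{proposition}\label{prop:clt}
The sequence $(S_n)$ is a martingale with $\E\max_{i\le n}|S_i|^2\le Cn$, and $S^{(n)}/\sqrt n$ converges in law to a Brownian motion $W$ with positive definite covariance $\Sigma=\lim n^{-1}\mathrm{Cov}(S_n)$. Consequently
\begin{equation}\label{modulus}
\lim_{m\to\infty}\limsup_{n\to\infty}n^{-1/2}\,\E\osc_n(m)=0 .
\end{equation}
\end{proposition}

\begin{proof}
The increments are $\overline{\Pi_{i-1}}\,a(M_i)$. Their norms are i.i.d.\ and square integrable, and $(\overline{\Pi_i})$ is an irreducible walk on a finite group. So the martingale invariance principle \cite{HH} applies, with $\Sigma$ the average of $\mathrm{Cov}(\bar t\,a(M_1))$ over this group. By \eqref{A1}, a vector in the kernel of $\Sigma$ is orthogonal to $a(T)\supset\Z^k$, hence is zero. Doob's inequality gives the moment bound, and with it the uniform integrability needed for \eqref{modulus}.
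\end{proof}

Let $B_j(\rho):=\{x\in V_j(\A):\|x\|\le\rho\}$.

\begin{lemma}\label{lem:size}
There is $c_0\ge1$ with the following property. If $t,t_1,\dots,t_q\in T$ and $b\ge0$ satisfy $\chi(a(t))\le\max_i\chi(a(t_i))+b$ for all $\chi\in\mathcal X$, then
\begin{equation}\label{cover}
tB_j(1)\subset t_1B_j(c_0e^b)+\dots+t_qB_j(c_0e^b).
\end{equation}
Moreover $\|tx\|\le c_0e^{|a(t)|}\|x\|$ for all $t\in T$ and $x\in U(\A)$, and
\begin{equation}\label{sizeR}
\log^+\|R_n\|\le C\Bigl(1+\log n+\max_{i\le n}|S_i|+\max_{i\le n}|g_i|\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
An irreducible $T_0$-submodule of $V_j(\Q_v)$ is a finite extension of $\Q_v$ on which $T_0$ acts by multiplication, hence by similarities of ratio $e^{\chi}$ for some $\chi\in\mathcal X$. Decompose each $V_j(\Q_v)$ into such submodules. Since $T/T_0$ is finite, the bound for $\|tx\|$ follows. For \eqref{cover}, assign each component of $x\in tB_j(1)$ to an index $i$ at which the corresponding $\chi(a(t_i))$ is largest.

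By Proposition \ref{prop:structure}(i) and induction on $j$, a product of $n$ elements of norm at most $\rho\ge1$ has norm at most $(2n\rho)^C$. Applied to a word in the generators, this gives $\log^+\|Q_i\|\le C|g_i|$. Applied to \eqref{Rn}, it then gives \eqref{sizeR}.
\end{proof}

By \eqref{A2}, $H_1<\infty$ and $\E\max_{i\le n}|g_i|=o(\sqrt n)$. We use the basic properties of the entropy $H$ and the relative entropy $\KL$ freely, see \cite{CT}. Two inequalities will be important. For independent, finitely supported random variables in an abelian group,
\begin{equation}\label{submod}
H(Z+A+A')-H(A+A')\le H(Z+A)-H(A),
\end{equation}
see \cite{KV}. For probability measures $\pi,\nu$ and $f\ge0$,
\begin{equation}\label{entineq}
\int f\,d\pi\le\KL(\pi\|\nu)+\log\int e^f\,d\nu .
\end{equation}

Finally, we need some facts on semialgebraic sets over $\Q_v$, that is, sets definable in this field. See \cite{BCR} for $v=\infty$ and \cite{Mac,vdD,SvdD} for finite $v$.

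\begin{theorem}\label{theorem:semialg}
Let $E\subset\Q_v^{m}\times\Q_v^{m'}$ be semialgebraic.
\begin{itemize}
\item[(i)] The projection of $E$ onto its image in $\Q_v^m$ has a semialgebraic section.
\item[(ii)] The number of isolated points in a fibre of this projection is uniformly bounded.
\item[(iii)] A semialgebraic map defined on a subset of $\Q_v^m$ is analytic on an open set that has full measure in its domain.
\end{itemize}
\end{theorem}

\section{Statement of results}\label{sect:statement}

The limit is described by a finite set of words in the characters of $T_0$. Let $\Omega_m$ be the pull-back of the volume form of $U$ under the multiplication map
$$U^m\to U,\qquad(z_1,\dots,z_m)\mapsto z_1\circ\dots\circ z_m .$$
Expand $\Omega_m$ in the coordinates $z_{i,\iota}$ of $z_i$ with respect to an eigenbasis of $T_0$. To each monomial with nonzero coefficient attach the word $(w_1,\dots,w_m)$, where $w_i$ is the product of the characters $\alpha_\iota$ over all factors $z_{i,\iota}$ and $dz_{i,\iota}$ of the monomial. Put $\ell:=ds$, and let $\mathcal W$ be the set of words obtained from $\Omega_\ell$. For a bounded path $\gamma:[0,1]\to\R^k$ define
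\begin{equation}\label{Phi}
\Phi(\gamma):=\sum_{v\in\mathcal P}\ \max_{w\in\mathcal W}\ \sup_{0\le u_1\le\dots\le u_\ell\le1}\ \sum_{i=1}^{\ell}w_i^v(\gamma(u_i)).
\end{equation}
This functional is convex, positively homogeneous and Lipschitz for the supremum norm. It does not depend on $\mu$.

Our main theorem says that the information is asymptotically a function of the projected path. It is proved in Section \ref{sect:conv}.

\begin{theorem}\label{theorem:main}
Let $\Gamma$ be a finitely generated, virtually solvable subgroup of $GL(d_0,\Q)$, and let $\mu$ satisfy \eqref{A1}--\eqref{A3}. Then
\begin{equation}\label{main}
\E\bigl|I_n-\Phi(S^{(n)})\bigr|=o(\sqrt n).
\end{equation}
Consequently $I_n/\sqrt n$ converges in law to $\Phi(W)$, and
$$\lim_{n\to\infty}\frac{H_n}{\sqrt n}=\h:=\E\Phi(W).$$
\end{theorem}

Thus $\mu$ enters the limit only through the covariance $\Sigma$. If $\Gamma$ is virtually nilpotent, then $H_n=O(\log n)$ and the limit is zero. The remaining case is described by the next theorem, proved in Section \ref{sect:nondeg}.

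\begin{theorem}\label{theorem:nondeg}
Suppose in addition that $\Gamma$ is not virtually nilpotent.
\begin{itemize}
\item The law of $\Phi(W)$ is absolutely continuous with support $[0,\infty)$, and
\begin{equation}\label{lower}
\h\ \ge\ \sqrt{\frac2\pi}\,\sum_{v\in\mathcal P}\sum_{\iota=1}^d\bigl(\mathrm{Var}\,\alpha_\iota^v(W_1)\bigr)^{1/2}\ >\ 0 .
\end{equation}
The first inequality is an equality if $U$ is abelian.
\item $H_{n+1}-H_n\sim\h/(2\sqrt n)$.
\item For $0<\theta<1$, let $x_\theta$ be defined by $\Prob(\Phi(W)\le x_\theta)=\theta$. Then
$$\log\min\{\#F:\ F\subset\Gamma,\ \mu^{*n}(F)\ge\theta\}\sim x_\theta\sqrt n .$$
\end{itemize}
\end{theorem}

\begin{remark}
Let $\Gamma=\Z^d\rtimes_A\Z$, where $A\in GL(d,\Z)$ has infinite order and is diagonalizable with eigenvalues $\lambda_\iota$. Then $U$ is abelian, and \eqref{sol} holds with $\log\lambda$ replaced by the logarithmic Mahler measure $\sum_\iota\log^+|\lambda_\iota|$. For $BS(1,q)$ with $q\ge2$ it holds with $\lambda=q$. Here one extreme of $W$ comes from the real place and the other from the primes dividing $q$.
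\end{remark}

\begin{remark}
Let $A$ be as in \eqref{sol}. It acts by $(x,z)\mapsto(Ax,z)$ on the Heisenberg group $\Z^2\times\Z$ with product $(x+x',z+z'+\det(x,x'))$. Let $\Gamma$ be the semidirect product with $\Z$. In eigencoordinates $(\xi,\eta,z)$, the monomials of $\Omega_m$ are $d\xi_i\,d\eta_{i'}\,dz_{i''}$, then $\eta_h\,d\xi_i\,d\xi_{i'}\,d\eta_{i''}$ with $i\le h\le i'$ and $i<i'$, and those obtained by exchanging $\xi$ and $\eta$. Therefore $\Phi(\gamma)=\log\lambda\cdot\max\{\Psi(\gamma),\Psi(-\gamma)\}$, where
$$\Psi(\gamma)=\sup_{u_1\le u_2\le u_3}\bigl(\gamma(u_1)-\gamma(u_2)+\gamma(u_3)\bigr)-\inf\gamma .$$
This is not a function of the range of $\gamma$. Last passage functionals are known to govern the matrix entries of Brownian motion on solvable Lie groups, see \cite{BBO}.
\end{remark}

\begin{remark}
We do not claim an almost sure version of \eqref{main}, and we do not treat walks with drift.
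\end{remark}

\section{On the entropy of an abelian layer}\label{sect:layer}

In this section $j$ is fixed, and we abbreviate $B=B_j$. By a \emph{body} we mean a subset of $V_j(\A)$ that is the product of a symmetric compact convex set with nonempty interior at $\infty$ and of compact open subgroups at the finite places. Sums, intersections and images under $T$ of bodies are bodies. We write $uK$ for the body $K$ with its real factor dilated by $u>0$, so that $K+K=2K$. For bodies $K,K'$,
\begin{align}
&\vol(K\cap K')\,\vol(K+K')\le C\vol K\,\vol K',\label{B1}\\
&\#(\Lambda\cap K)\ge c\vol K,\label{B2}\\
&\#(\Lambda\cap K)\le C\vol K\quad\text{if }K\supset tB(1)\text{ for some }t\in T.\label{B3}
\end{align}
Indeed, $\mathbf 1_{2K}*\mathbf 1_{2K'}\ge\vol(K\cap K')$ on $K+K'$, which gives \eqref{B1}. Some translate of $\frac12K$ contains at least $\vol(\frac12K)$ lattice points, and their differences lie in $K$; this gives \eqref{B2}. For \eqref{B3}, note that $tB(1)$ contains a fundamental domain of volume one, whose translates by $\Lambda\cap K$ lie in $2K$.

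For $\rho\ge1$, the box $B(\rho)$ is the image of $B(1)$ under multiplication by a unit of $\A$. This map commutes with $T$ and multiplies volumes by at most $\rho^C$. Hence
\begin{equation}\label{B4}
\vol\sum_i t_iB(\rho)\le\rho^C\vol\sum_i t_iB(1).
\end{equation}
Also $\vol B(\rho\rho')\le C\rho^C\vol B(\rho')$ for $\rho,\rho'\ge1$.

We show that the $j$-th layer of $X_n$ fills, in the sense of entropy, the body
$$K_n^j:=\sum_{i=0}^n\Pi_iB(1).$$

\begin{proposition}\label{prop:layer}
For fixed $m$, uniformly in $0\le n_1\le\dots\le n_m=n$,
$$H\bigl(X_nU_{j+1}\,\big|\,X_{n_1}U_j,\dots,X_{n_m}U_j\bigr)\ \ge\ \E\log\vol K^j_n-o(\sqrt n).$$
\end{proposition}

If $T_0$ acts trivially on $V_j$, then $\log\vol K_n^j=O(\log n)$ and there is nothing to prove. So we assume that it does not. The plan is to add independent digits at $O(\sqrt n)$ record times of the walk. These digits alone have nearly the required entropy, while each of them raises the entropy of the walk by only $o(1)$.

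We first split off a part of the steps that lies in $U_j$. Choose $p_0\ge1$ with $\mu^{*p_0}(e)>0$. By \eqref{A1}, for each $g\in\Gamma$ we have $g^{p_0}\in\supp\mu^{*p}$ for all large multiples $p$ of $p_0$. By Proposition \ref{prop:structure}(iii), there are thus an integer $p$ and elements $\gamma_1,\gamma_2,\ldots\in\Gamma\cap U_j$, whose $j$-th components $e_1,e_2,\dots$ form a basis of $V_j$, such that
$$\mu^{*p}=\vartheta\mu_0+(1-\vartheta)\mu_1 .$$
Here $0<\vartheta<1$, $\mu_0$ is uniform on $\{e,\gamma_1^{\pm1},\gamma_2^{\pm1},\dots\}$, and $\mu_1$ is a probability measure. As $\Sigma$ is positive definite, we may take $p$ so large that $S_p$ is not concentrated on a hyperplane.

On an enlarged probability space, each block $X_{p(i-1)}^{-1}X_{pi}$ is independently \emph{marked} with probability $\vartheta$. It has law $\mu_0$ if it is marked and law $\mu_1$ otherwise. Let $\omega_i$ record whether the $i$-th block is marked and, if it is not, its value. The sequence $\omega=(\omega_i)$ is i.i.d.\ and determines $X_{pi}U_j$, $\Pi_i':=\Pi_{pi}$ and $S_i':=S_{pi}$. Put
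$$A_{i,i'}:=\sum_{i<h\le i',\ h\text{ marked}}\Pi'_{h-1}Z_h,\qquad\eta_N:=H(A_{0,N}\mid\omega).$$
Here $Z_0,Z_1,\dots$ are i.i.d., uniform on $\{0,\pm e_1,\pm e_2,\dots\}$ and independent of $\omega$, and $Z_h$ is the $j$-th component of the $h$-th block if that block is marked. Modulo $U_{j+1}$, the element $X_{pN}$ is $A_{0,N}$ times the product of the unmarked blocks. Hence
\begin{equation}\label{etaN}
H(X_{pN}U_{j+1}\mid\omega)=\eta_N .
\end{equation}
For a finitely supported random vector $Z\in V_j(\Q)$, independent of $\omega$ and $(Z_h)_{h\ge1}$, let
$$\kappa_N(Z):=H(Z+A_{0,N}\mid\omega)-\eta_N .$$

\begin{lemma}\label{lem:cost}
If $Z$ takes its values in $\Z e_1+\Z e_2+\cdots$, then $\kappa_N(Z)\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{submod}, $\kappa_N(Z)$ is nonincreasing in $N$ and subadditive under independent sums. Conditioning on $\omega_1$ gives $\eta_{N+1}-\eta_N=\vartheta\kappa_N(Z_0)$. By \eqref{B3} and Lemma \ref{lem:size},
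$$\eta_N\le C\,\E\Bigl(1+\log N+\max_{i\le N}|S_i'|\Bigr)=O(\sqrt N).$$
Thus $\kappa_N(Z_0)\to0$, and the same holds for any finite sum $\tilde Z$ of independent copies of $Z_0$.

With enough summands, the law of $\tilde Z$ dominates $\epsilon$ times the law of $Z$ for some $\epsilon>0$. Now $\kappa_N(Z)$ is the mutual information of $Z$ and $Z+A_{0,N}$ given $\omega$. It is therefore nonnegative and concave in the law of $Z$, and so $\epsilon\kappa_N(Z)\le\kappa_N(\tilde Z)$.
\end{proof}

Let $b\ge1$ and $\rho:=c_0e^b$. Define stopping times for $\omega$ by $\tau_0:=0$ and
$$\tau_{h+1}:=\inf\Bigl\{i>\tau_h:\ \chi(S_i')>\max_{h'\le h}\chi(S'_{\tau_{h'}})+b\ \text{ for some }\chi\in\mathcal X\Bigr\}.$$
Let $N:=\lfloor n/p\rfloor$, and let $N^*$ be the largest $h$ with $\tau_h\le N$. Let $Z_0',Z_1',\dots$ be uniform on $\Lambda\cap B(\rho)$, independent of each other and of everything else, and put
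$$Y_h:=\sum_{h'\le h}\Pi'_{\tau_{h'}}Z'_{h'} .$$

\begin{lemma}\label{lem:digits}
We have $\E N^*\le C\sqrt n/b$. Moreover,
$$H(Y_{N^*}\mid\omega)\ge\E\log\vol K_n^j-\epsilon(b)\sqrt n-o(\sqrt n),$$
where $\epsilon(b)\to0$ as $b\to\infty$.
\end{lemma}

\begin{proof}
At each $\tau_h$, $h\ge1$, one of the maxima in the definition increases by more than $b$. So $bN^*\le\sum_{\chi\in\mathcal X}\max_{i\le N}\chi(S_i')$, which gives the first claim.

Fix $\omega$. Put $\Delta_i:=|S_i'-S_{i-1}'|$ and $E_h:=\sum_{h'\le h}\Pi'_{\tau_{h'}}B(\rho)$. Then $Y_h\in E_h$, and by \eqref{cover},
\begin{equation}\label{inside}
\Pi_i'B(1)\subset E_h\quad\text{for all }i<\tau_{h+1}.
\end{equation}
Let $\pi_h$ be the largest atom of $Y_h$. For $h\ge1$ put $\lambda_h:=\exp((\Delta_{\tau_h}-b)^+)$ and
$$K:=E_{h-1}\cap\Pi'_{\tau_h}B(\lambda_h\rho).$$
By \eqref{inside} and \eqref{cover}, $K$ contains $\Pi'_{\tau_h-1}B(1)$. Two values of $\Pi'_{\tau_h}Z_h'$ that are compatible with the same value of $Y_h$ differ by an element of $\Lambda\cap2K$. Using \eqref{B2}, \eqref{B3} and then \eqref{B1}, we obtain
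$$\pi_h\le C\pi_{h-1}\frac{\vol K}{\vol B(\rho)}\le C\lambda_h^C\,\pi_{h-1}\frac{\vol E_{h-1}}{\vol E_h}.$$
Since $\pi_0\vol E_0\le C$, it follows that
\begin{equation}\label{digits1}
H(Y_{N^*}\mid\omega)\ge\E\log\vol E_{N^*}-C\Bigl(1+\E N^*+\E\sum_{h=1}^{N^*}(\Delta_{\tau_h}-b)^+\Bigr).
\end{equation}

To bound the last sum, fix $\chi\in\mathcal X\setminus\{0\}$ and let $\xi_i:=\max_{i'\le i}\chi(S'_{i'})-\chi(S_i')$. We claim that for $x\ge0$,
\begin{equation}\label{reflected}
\sum_{i<N}\Prob(\xi_i\le x)\le C(1+x)\sqrt n .
\end{equation}
Let $f(u):=\int_0^{u^+}\min\{y,x+1\}\,dy$ and $\delta:=\chi(S'_{i+1}-S_i')$. Then $f$ is convex and $f(\xi_{i+1})=f(\xi_i-\delta)$, so
$$f(\xi_{i+1})-f(\xi_i)+f'(\xi_i)\,\delta\ \ge\ \tfrac12\min\{\delta^-,1\}^2\,\mathbf 1_{\{\xi_i\le x\}}.$$
Given the past, $\delta$ has one of finitely many centred nondegenerate laws. Hence $\E f(\xi_{i+1})-\E f(\xi_i)\ge c\,\Prob(\xi_i\le x)$. As $\E f(\xi_N)\le(1+x)\E\xi_N$, this proves \eqref{reflected}.

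If $i=\tau_h$ with $h\ge1$, then $i$ is a record time of some $\chi\neq0$, and for this $\chi$ we have $\xi_{i-1}\le\Delta_i$. The $\Delta_i$ are identically distributed and square integrable, and each is independent of the past. So \eqref{reflected} yields
\begin{equation}\label{digits2}
\E\sum_{h=1}^{N^*}(\Delta_{\tau_h}-b)^+\le C\sqrt n\ \E\bigl[(\Delta_1-b)^+(1+\Delta_1)\bigr],
\end{equation}
and the last expectation tends to zero as $b\to\infty$.

Finally, let $\Delta^*:=p\max_{i\le n}|a(M_i)|$. For $i\le n$ we have $\Pi_iB(1)\subset\Pi'_{\lfloor i/p\rfloor}B(c_0e^{\Delta^*})$. By \eqref{B4} and \eqref{inside},
$$\log\vol K_n^j\le\log\vol E_{N^*}+C(1+\log n+\Delta^*).$$
Since $\E\Delta^*=o(\sqrt n)$, the lemma follows from \eqref{digits1} and \eqref{digits2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:layer}]
Given $b$, choose an integer $q\ge1$ such that $qZ_0'$ takes its values in $\Z e_1+\Z e_2+\cdots$. Fix $N'\ge1$. Then
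$$H(Y_{N^*}\mid\omega)=H(qY_{N^*}\mid\omega)\le H(qY_{N^*}+A_{0,N+N'}\mid\omega).$$
For fixed $\omega$, add the summands of $qY_{N^*}$ to $A_{0,N+N'}$ one at a time. By \eqref{submod}, the $h$-th summand increases the entropy by no more than it increases the entropy of $A_{\tau_h,\tau_h+N'}$. After applying $(\Pi'_{\tau_h})^{-1}$, one sees that the latter increase depends only on $\omega_{\tau_h+1},\dots,\omega_{\tau_h+N'}$. By the strong Markov property, its mean given $\{\tau_h\le N\}$ is $\kappa_{N'}(qZ_0')$. Therefore
$$H(Y_{N^*}\mid\omega)\le\eta_N+CN'+(1+\E N^*)\,\kappa_{N'}(qZ_0').$$
Divide by $\sqrt n$, and let first $n$, then $N'$, then $b$ tend to infinity. Lemmas \ref{lem:cost} and \ref{lem:digits} give
$$\eta_N\ge\E\log\vol K_n^j-o(\sqrt n).$$

Now let $\Theta$ be the list of the elements $X_{p\lfloor n_i/p\rfloor}^{-1}X_{n_i}$, $i\le m$. Then $H(\Theta)\le mpH_1$, and $(\omega,\Theta)$ determines all the cosets $X_{n_i}U_j$. By \eqref{etaN}, the entropy in the proposition is at least
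$$H(X_{pN}U_{j+1}\mid\omega,\Theta)\ge\eta_N-mpH_1 .\qedhere$$
\end{proof}

\section{On polynomial images of the uniform distribution}\label{sect:poly}

We now measure the image of a box under a polynomial map by the minors of its derivative, in the spirit of \cite{NSW}. The first estimate below is a form of Yomdin's quantitative Sard theorem \cite{YC}, and the second rests on a sublevel set bound of Remez type, compare \cite{CW}. We give the proofs because we need all places, and an exponent that does not depend on the number of variables.

\begin{lemma}\label{lem:poly}
For $v\in\mathcal P$, let $F_v:\Q_v^M\to\Q_v^d$ be a polynomial map of degree at most $s$. Let $J_v$ be the largest absolute value of a coefficient of a $d\times d$ minor of $dF_v$, and suppose that $J:=\prod_vJ_v>0$. Let $F=(F_v):\A^M\to\A^d$, and let $Z$ be uniform on $O:=\{z\in\A^M:\|z\|\le1\}$. Then, with $\beta:=1/(2\ell\,\#\mathcal P)$,
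$$\vol F(O)\le C_MJ,\qquad\Prob(F(Z)\in E)\le C_M\Bigl(\frac{\vol E}{J}\Bigr)^{\beta}\quad\text{for all Borel sets }E .$$
\end{lemma}

\begin{proof}
Fix $v$. Let $O_v$ be the unit ball of $\Q_v$, and let $P_I$ be the minor of $dF_v$ that belongs to a set $I$ of $d$ variables. It has degree at most $\ell$.

By Theorem \ref{theorem:semialg}(i), $F_v$ has a section $\psi:F_v(O_v^M)\to O_v^M$ that is semialgebraic jointly in its argument and in the coefficients of $F_v$. By part (iii), $\psi$ is analytic on an open set of full measure. There the Cauchy--Binet formula gives
$$1=\Bigl|\sum_IP_I(\psi)\det d\psi_I\Bigr|_v\le C_MJ_v\sum_I|\det d\psi_I|_v .$$
A point at which $\det d\psi_I\ne0$ is isolated in its fibre of $\psi_I$. By part (ii) and the change of variables formula, $\int|\det d\psi_I|_v\le C_M$. Hence $\vol F_v(O_v^M)\le C_MJ_v$, which proves the first claim.

For the second, choose $I$ and $z_0\in O_v^M$ with $|P_I(z_0)|_v\ge c_MJ_v$. We show that for $\tau>0$,
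\begin{equation}\label{sublevel}
\Prob\bigl(|P_I(Z_v)|_v\le\tau|P_I(z_0)|_v\bigr)\le C_M\tau^{1/\ell}.
\end{equation}
Let $f$ be a polynomial in one variable of degree at most $\ell$, with $f(0)\ne0$. If the set $\{u\in O_v:|f(u)|_v\le\tau|f(0)|_v\}$ has measure $\epsilon>0$, it contains $\ell+1$ points at mutual distance at least $c\epsilon$. Lagrange interpolation then gives $1\le C\tau\epsilon^{-\ell}$. Apply this to $f(u)=P_I(z_0+uz)$ for each $z$. If $u$ is uniform on $O_v$ and $z$ is independent and uniform on the ball of radius $4$ in $\Q_v^M$, the density of $z_0+uz$ is at least $c_M$ on $O_v^M$. This proves \eqref{sublevel}.

Now fix the variables outside $I$. By B\'ezout's theorem, each point has at most $s^d$ preimages with $P_I\ne0$. So, off the event in \eqref{sublevel}, the law of $F_v(Z_v)$ has density at most $C_M/(\tau J_v)$. The $Z_v$ are independent, whence
$$\Prob(F(Z)\in E)\le C_M\Bigl(\tau^{1/\ell}+\tau^{-\#\mathcal P}\,\frac{\vol E}{J}\Bigr).$$
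We may assume $0<\vol E\le J$, and we take $\tau=(\vol E/J)^{1/(2\#\mathcal P)}$.
\end{proof}

\begin{lemma}\label{lem:model}
Let $m\ge\ell$, $t_0,\dots,t_{m-1}\in T$ and $1\le\rho_1\le\dots\le\rho_s$. Let $Z_1,\dots,Z_m$ be independent and uniform on $\prod_jB_j(3\rho_j)$, and put $Y:=t_0Z_1\circ\dots\circ t_{m-1}Z_m$. There is $J>0$ such that the range of $Y$ has volume at most $C_mJ$,
$$\Prob(Y\in E)\le C_m(\vol E/J)^\beta\quad\text{for all Borel sets }E,$$
and
\begin{equation}\label{logJ}
\Bigl|\log J-\sum_{v\in\mathcal P}\max_{w\in\mathcal W}\ \max_{0\le i_1<\dots<i_\ell<m}\ \sum_{h=1}^\ell w_h^v(a(t_{i_h}))\Bigr|\le C\log\rho_s+C_m .
\end{equation}
\end{lemma}

\begin{proof}
The box $\prod_jB_j(3\rho_j)$ is the image of the unit box under a diagonal matrix $\lambda$ over $\A$, whose entries have absolute values between $1$ and $3\rho_s$. Apply Lemma \ref{lem:poly} to the map $(z_i)\mapsto t_0\lambda z_1\circ\dots\circ t_{m-1}\lambda z_m$. Then $J_v$ is the largest absolute value of a coefficient of $\Omega_m$ after the substitution $z_i\mapsto t_{i-1}\lambda z_i$. It remains to prove \eqref{logJ}.

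Every monomial of $\Omega_m$ has at most $\ell=ds$ factors, differentials included, whatever the value of $m$. So a linear substitution that has norm at most $\rho\ge1$, together with its inverse, changes the largest coefficient by a factor of at most $C_m\rho^{\ell}$. Write $t_i=t_i^0f_i$ with $t_i^0\in T_0$ and $f_i$ in a fixed finite set; then $a(t_i)-t_i^0$ is bounded. Up to the error allowed in \eqref{logJ}, we may drop the factors $f_i\lambda$ and pass to the eigenbasis. There, the substitution multiplies a monomial with word $(w_1,\dots,w_m)$ by $\prod_iw_i(t^0_{i-1})$.

Finally, setting $z_i=0$ for all but $\ell$ indices turns $\Omega_m$ into $\Omega_\ell$, and each monomial involves at most $\ell$ indices. So the monomials of $\Omega_m$ are exactly those obtained from the monomials of $\Omega_\ell$ by an increasing relabelling of the indices.
\end{proof}

\section{Convergence of the information}\label{sect:conv}

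To compare the walk with the product in Lemma \ref{lem:model}, we observe each layer on its own grid of times. Deeper layers get coarser grids. Commutators produced in the upper layers are then small compared with the noise that the deeper layers receive.

Fix $\epsilon>0$. Starting from $m_s:=1$, use \eqref{modulus} to choose $m_{s-1},\dots,m_0$ successively, with $m_{j-1}$ a multiple of $m_j$, such that $m:=m_0\ge\ell$ and
\begin{equation}\label{grids}
m_j\,\limsup_{n\to\infty}n^{-1/2}\,\E\osc_n(m_{j-1})\le\epsilon,\qquad1\le j\le s .
\end{equation}
Constants without a subscript do not depend on $\epsilon$ or the $m_j$. The terms $o(\sqrt n)$ and $O(\log n)$ may depend on them.

For $0\le i\le m$ put $n_i:=\lfloor in/m\rfloor$, $t_i:=\Pi_{n_i}$ and $x_i:=R_{n_i}$. Let $\mathcal I_j$ be the set of multiples of $m/m_j$ in $[0,m]$, so that $\mathcal I_0\supset\dots\supset\mathcal I_s=\{0,m\}$. The \emph{windows of level $j$} are the $m_j$ integer intervals $(i',i'']$ between consecutive points of $\mathcal I_j$.

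A \emph{chain} is a sequence $y=(y_0,\dots,y_m)$ in $\Lambda$ with $y_0=0$. Its increments and its \emph{outline} are
$$\partial_iy:=t_{i-1}^{-1}\bigl((-y_{i-1})\circ y_i\bigr),\qquad\Xi(y):=\bigl(y_i\circ U_{j+1}\bigr)_{1\le j\le s,\ i\in\mathcal I_j}.$$
The outline determines $y_m$. We will condition on
$$\zeta:=(t_1,\dots,t_m,r),\qquad r:=\bigl\lceil\max_i\log^+\|\partial_ix\|\bigr\rceil .$$
Since $\partial_ix$ is the $U$-component of $X_{n_{i-1}}^{-1}X_{n_i}$, \eqref{sizeR} gives $\E r\le C\,\E\osc_n(m)+o(\sqrt n)$. As $T$ has polynomial growth, it follows that
\begin{equation}\label{Hzeta}
H(\zeta)=O(\log n).
\end{equation}

Let $\delta_j$ be the largest diameter of $\{a(t_i):i'\le i\le i''\}$ over the windows $(i',i'']$ of level $j$. Then $\delta_0\le\dots\le\delta_s$ and $\delta_j\le\osc_n(m_j)$. With a large constant $C_1$, define
$$\rho_0:=1,\qquad\rho_j:=\bigl(C_1m\,e^{r+\delta_{j-1}}\rho_{j-1}\bigr)^s,\qquad\mathbf B(u):=\prod_{j=1}^sB_j(u\rho_j).$$
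These are functions of $\zeta$, and $\log\rho_j\le C(1+\log m+r+\delta_{j-1})$. By \eqref{grids},
\begin{equation}\label{radii}
\sum_{j=1}^sm_j\,\E\log\rho_j\le C\epsilon\sqrt n+o(\sqrt n).
\end{equation}

Given $\zeta$, let $Z_1,\dots,Z_m$ be independent and uniform on $\mathbf B(3)$, and put $Y_i:=t_0Z_1\circ\dots\circ t_{i-1}Z_i$. Define a random chain $\hat y$ by $Y_i\in\hat y_i\circ t_iD$. We write $\mathbf P_\zeta$ for probabilities in this auxiliary model. For a window $I$ of level $j\ge1$, let
$$K_{j,I}:=\sum_{i\in I}t_{i-1}B_j(\rho_j).$$

\begin{lemma}\label{lem:outline}
Fix $\zeta$, and let $x$ be a chain with $\|\partial_ix\|\le e^r$ for all $i$. Then $x_m\circ t_mD$ is contained in the range of $Y_m$, and
$$\mathbf P_\zeta\bigl(\Xi(\hat y)=\Xi(x)\bigr)\ge c_m\prod_{j=1}^s\ \prod_{I\text{ of level }j}\frac1{\vol K_{j,I}} .$$
\end{lemma}

\begin{proof}
Call a chain $y$ \emph{admissible} if $\partial_iy\in\mathbf B(2)$ for all $i$. Let $y$ be admissible, $o_0=0$ and $o_1,\dots,o_m\in D$. The values $Y_i=y_i\circ t_io_i$ correspond to
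$$Z_i=(-o_{i-1})\circ\partial_iy\circ t_{i-1}^{-1}t_io_i .$$
The outer factors have norm at most $c_0e^{\delta_0}$. By \eqref{triple} and the definition of $\rho_j$, we get $Z_i\in\mathbf B(3)$ if $C_1$ is large. Since $x$ is admissible, the first claim follows. The map $(Z_i)\mapsto(Y_i)$ preserves volume and $\vol D=1$, so also
\begin{equation}\label{admissible}
\mathbf P_\zeta(\hat y=y)=(\vol\mathbf B(3))^{-m}\quad\text{for every admissible }y.
\end{equation}

We now construct many admissible chains with the outline of $x$. For each $j\ge1$ and each window $I$ of level $j$, choose
\begin{equation}\label{bridges}
u_{i,j}\in\Lambda\cap t_{i-1}B_j(\rho_j)\quad(i\in I)\qquad\text{with}\qquad\sum_{i\in I}u_{i,j}=0 .
\end{equation}
Let $z_i\in\Lambda$ have the components $(z_i)_j:=\sum_{h\le i}u_{h,j}$, and put $y_i:=x_i\circ z_i$. Different choices give different chains. If $i\in\mathcal I_j$, then $z_i\in U_{j+1}$, so $\Xi(y)=\Xi(x)$. Moreover,
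$$\partial_iy=(-t_{i-1}^{-1}z_{i-1})\circ\partial_ix\circ t_{i-1}^{-1}z_i .$$
In the sums defining $(z_{i-1})_j$ and $(z_i)_j$, only the window of level $j$ that contains $i$ contributes. So the $j$-th components of the two outer factors have norm at most $c_0me^{\delta_j}\rho_j$. Using this for the components of index less than $j$, we get from \eqref{triple} that
$$\bigl\|(\partial_iy)_j-t_{i-1}^{-1}u_{i,j}\bigr\|\le e^r+C\bigl(c_0m\,e^{r+\delta_{j-1}}\rho_{j-1}\bigr)^s\le\rho_j$$
for large $C_1$. Thus $y$ is admissible.

It remains to count the solutions of \eqref{bridges} for one window. Summation maps $\prod_{i\in I}(\Lambda\cap\frac12t_{i-1}B_j(\rho_j))$ into $\Lambda\cap K_{j,I}$. By \eqref{B2} and \eqref{B3}, some fibre has at least
$$c_m\,(\vol B_j(3\rho_j))^{\#I}\big/\vol K_{j,I}$$
elements. Subtracting one element of this fibre from all its elements gives as many solutions of \eqref{bridges}. Multiply over all $j$ and $I$, and use \eqref{admissible}.
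\end{proof}

Let $\pi_\zeta$ be the conditional law of $R_n=x_m$ given $\zeta$, and let $\nu_\zeta$ be the law of $\hat y_m$ under $\mathbf P_\zeta$.

\begin{lemma}\label{lem:KL}
$\E\KL(\pi_\zeta\|\nu_\zeta)\le C\epsilon\sqrt n+o(\sqrt n)$.
\end{lemma}

\begin{proof}
The endpoint of a chain is a function of its outline. So the data processing inequality and Lemma \ref{lem:outline} give
\begin{equation}\label{KL1}
\E\KL(\pi_\zeta\|\nu_\zeta)\le\sum_{j,I}\E\log\vol K_{j,I}-H(\Xi(x)\mid\zeta)+C_m .
\end{equation}
Let $\Xi_j:=(X_{n_i}U_{j+1})_{i\in\mathcal I_j}$, and let $\mathcal G_j$ be generated by the cosets $X_{n_i}U_j$, $0\le i\le m$. Given $\zeta$, the outline of $x$ and $(\Xi_1,\dots,\Xi_s)$ determine each other. Also $\Xi_1,\dots,\Xi_{j-1}$ are $\mathcal G_j$-measurable. By the chain rule,
$$H(\Xi(x)\mid\zeta)\ge\sum_{j=1}^sH(\Xi_j\mid\mathcal G_j)-H(\zeta).$$
The increments of the walk over different windows of level $j$ are independent. Hence $H(\Xi_j\mid\mathcal G_j)$ is a sum, over these windows, of entropies of the kind bounded in Proposition \ref{prop:layer}. Writing $n_I:=n_{i''}-n_{i'}$ for $I=(i',i'']$ and using \eqref{Hzeta}, we obtain
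$$H(\Xi(x)\mid\zeta)\ge\sum_{j,I}\E\log\vol K^j_{n_I}-o(\sqrt n).$$
On the other hand, by \eqref{B4} and the $T$-invariance of volume,
$$\E\log\vol K_{j,I}\le\E\log\vol K^j_{n_I}+C\,\E\log\rho_j .$$
Insert both bounds in \eqref{KL1} and apply \eqref{radii}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $J=J(\zeta)$ be the number that Lemma \ref{lem:model} attaches to $Y_m$. Given $u_1\le\dots\le u_\ell$ in $[0,1]$, the indices $i_h:=\min\{\lfloor u_hm\rfloor,m-\ell\}+h-1$ increase strictly, are smaller than $m$, and satisfy $|i_h-u_hm|\le\ell$. So the sum in \eqref{logJ} differs from $\Phi(S^{(n)})$ by at most $C\osc_n(m)$. By \eqref{grids} and \eqref{radii},
\begin{equation}\label{step1}
\E\bigl|\log J-\Phi(S^{(n)})\bigr|\le C\epsilon\sqrt n+o(\sqrt n).
\end{equation}

We first bound $I_n$ from above. The sets $x\circ t_mD$, $x\in\supp\pi_\zeta$, are disjoint and have volume one. By Lemma \ref{lem:outline} they lie in the range of $Y_m$. Hence
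$$\E\bigl[1/\pi_\zeta(R_n)\,\big|\,\zeta\bigr]=\#\supp\pi_\zeta\le C_mJ,$$
and Jensen's inequality gives $\E(-\log\pi_\zeta(R_n)-\log J)^+\le C_m$. Now $\mu^{*n}(X_n)$ is at least $\pi_\zeta(R_n)$ times the probability of the observed value of $\zeta$. Thus
\begin{equation}\label{step2}
\E(I_n-\log J)^+\le H(\zeta)+C_m=O(\log n).
\end{equation}

Next we bound $H_n$ from below. For $u\ge1$, the set $F:=\{x:J\nu_\zeta(x)\ge u\}$ has at most $J/u$ elements. Lemma \ref{lem:model} with $E=F\circ t_mD$ gives $\nu_\zeta(F)\le C_mu^{-\beta}$. So $f:=\frac\beta2\log^+(J\nu_\zeta)$ satisfies $\int e^f d\nu_\zeta\le C_m$. By \eqref{entineq},
\begin{align*}
H(\pi_\zeta)&=\log J-\int\log(J\nu_\zeta)\,d\pi_\zeta-\KL(\pi_\zeta\|\nu_\zeta)\\
&\ge\log J-\Bigl(1+\frac2\beta\Bigr)\KL(\pi_\zeta\|\nu_\zeta)-C_m .
\end{align*}
Since $\beta$ does not depend on $m$, Lemma \ref{lem:KL} yields
\begin{equation}\label{step3}
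H_n\ge\E H(\pi_\zeta)\ge\E\log J-C\epsilon\sqrt n-o(\sqrt n).
\end{equation}

By \eqref{step2} and \eqref{step3},
$$\E|I_n-\log J|=2\,\E(I_n-\log J)^+-(H_n-\E\log J)\le C\epsilon\sqrt n+o(\sqrt n).$$
As $\epsilon$ was arbitrary, this and \eqref{step1} prove \eqref{main}. The remaining assertions follow from Proposition \ref{prop:clt}, because $\Phi$ is Lipschitz and positively homogeneous.
\end{proof}

\section{The limit law is nondegenerate}\label{sect:nondeg}

From now on $\Gamma$ is not virtually nilpotent.

\begin{lemma}\label{lem:kron}
The set $\mathcal X$ contains a nonzero form.
\end{lemma}

\begin{proof}
Suppose not, and let $t\in T_0$. Since $t$ acts by a matrix in $GL(d,\mathcal O)$, its eigenvalues have absolute value one at the places outside $\mathcal P$. By assumption the same holds at the places in $\mathcal P$. The set of eigenvalues is Galois invariant, so Kronecker's theorem shows that they are roots of unity. Hence a subgroup of finite index in $T_0$ acts trivially on $U$. Its preimage in $\Gamma$ is nilpotent and has finite index, a contradiction.
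\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:nondeg}]
The part of $\Omega_\ell$ with constant coefficients is $\bigwedge_{\iota}\sum_i dz_{i,\iota}$, and this is all of $\Omega_\ell$ if $U$ is abelian. Since $\ell\ge d$, it follows that
$$\Phi(\gamma)\ge\sum_{v\in\mathcal P}\sum_{\iota=1}^d\ \sup_{0\le u\le1}\alpha_\iota^v(\gamma(u)),$$
with equality for abelian $U$. Together with Lemma \ref{lem:kron} and the positive definiteness of $\Sigma$, this gives \eqref{lower} and shows that $\Phi(W)>0$ a.s.

The law of $W$ charges every nonempty open set of continuous paths starting at $0$. As $\Phi$ is continuous and positively homogeneous, $\Phi(W)$ has support $[0,\infty)$. Furthermore, $\Phi(W)$ is a finite supremum of countably many jointly Gaussian variables. By Tsirelson's theorem \cite{Tsi}, the law of such a supremum is absolutely continuous, except for a possible atom at the left end of its support. We have seen that there is no atom at $0$.

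The sequence $H_{n+1}-H_n$ is nonincreasing \cite{KV}. So the second assertion follows from $H_n\sim\h\sqrt n$ and the monotone density theorem.

For the third, let $\Psi$ be the distribution function of $\Phi(W)$, which is continuous and strictly increasing on $[0,\infty)$. The set $\{g:\mu^{*n}(g)\ge e^{-x\sqrt n}\}$ has at most $e^{x\sqrt n}$ elements, and its mass tends to $\Psi(x)$. This gives the upper bound, on taking $x>x_\theta$. Conversely, let $x<x'<x_\theta$ and $\#F\le e^{x\sqrt n}$. Then
$$\mu^{*n}(F)\le\Prob(I_n\le x'\sqrt n)+e^{-(x'-x)\sqrt n},$$
and the right hand side tends to $\Psi(x')<\theta$.
\end{proof}

\end{document}
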